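\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Stable tameness of all automorphisms of $F\langle x,y,z\rangle$]
{Stable tameness of all automorphisms of $F\langle x,y,z\rangle$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 16S10, 16W20. Secondary 13F20, 14R10, 16W25.}
\keywords{Automorphisms, coordinates, free associative algebras, stable tameness, double derivations, lifting problem.}

\maketitle

\noindent {\bf Abstract.} We show that, over any field $F$, each automorphism of the free associative algebra $F\langle x,y,z\rangle$ is tame once a single variable is added. No variable is assumed to be fixed. The proof gives generators of the whole automorphism group. It follows that all coordinates of $F\langle x,y,z\rangle$ are stably tame, and that an automorphism of $F[x,y,z]$ lifts to $F\langle x,y,z\rangle$ if and only if it is tame.

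\section{\bf Introduction and main results}

\noindent Let $F$ be a field. Algebras and their homomorphisms are taken over $F$, and an automorphism is written as the list of the images of the variables. An automorphism of $F\langle x_1,\dots,x_n\rangle$ or $F[x_1,\dots,x_n]$ is {\it elementary} if it replaces one variable $x_i$ by $cx_i+h$, where $c\in F^*$ and $h$ does not involve $x_i$, and fixes the others. Products of elementary automorphisms are called {\it tame}. An automorphism is {\it stably tame} if it is tame after finitely many new variables, all left fixed, have been adjoined.

\medskip

\noindent It is an old question whether all automorphisms of these algebras are stably tame. The automorphisms of $F\langle x,y\rangle$ are tame, by Czerniakiewicz \cite{Cz} and Makar-Limanov \cite{ML}. In rank three the known results concern special classes. Smith \cite{Sm} treated a class containing the Nagata automorphism, and Berson, van den Essen and Wright \cite{BEW} treated all automorphisms of $F[x,y,z]$ that fix $z$. For $F\langle x,y,z\rangle$, Drensky and Yu \cite{DY} dealt with the automorphisms that fix $z$ and are linear in $x,y$. Belov-Kanel and Yu \cite{BY2} then showed that one extra variable suffices for every automorphism fixing $z$. As far as we know, this has remained the strongest result in rank three. We remove its hypothesis.

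\begin{theorem}\label{main}
Let $F$ be any field and let $(f_1,f_2,f_3)$ be any automorphism of $F\langle x,y,z\rangle$. Then $(f_1,f_2,f_3,t)$ is a tame automorphism of $F\langle x,y,z,t\rangle$.
\end{theorem}

\noindent The extra variable cannot be spared: Umirbaev \cite{U} proved that the Anick automorphism $(x+z(xz-zy),\,y+(xz-zy)z,\,z)$ is not tame in characteristic zero.

\medskip

\noindent Theorem \ref{main} comes from a description of the automorphism group. Write $z_l$ and $z_r$ for left and right multiplication by $z$, and put $S=F[z_l,z_r]$.

\begin{theorem}\label{generators}
The group $\Aut F\langle x,y,z\rangle$ is generated by

\noindent {\rm i)} the elementary automorphisms;

\noindent {\rm ii)} the automorphisms $(a_{11}x+a_{12}y,\ a_{21}x+a_{22}y,\ z)$ with $(a_{ij})\in GL_2(S)$;

\noindent {\rm iii)} the automorphisms $(x+bh,\ y-ah,\ z)$ with $a,b\in S$ and $h\in F\langle z,\,ax+by\rangle$.
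\end{theorem}

\noindent Types ii) and iii) occur in the description of the stabilizer of $z$ in \cite{BY1,BY2}. Our proof does not use that description.

\medskip

\noindent A component of an automorphism is called a {\it coordinate}, and it is {\it stably tame} if it is a component of a stably tame automorphism. Theorem \ref{main} immediately gives the next statement, proved in \cite{BY2} for components of automorphisms fixing $z$.

\begin{theorem}\label{coordinates}
All coordinates of $F\langle x,y,z\rangle$ are stably tame.
\end{theorem}

\noindent The {\it lifting problem} \cite{UY,BY1} asks which automorphisms of $F[x,y,z]$ are induced by automorphisms of $F\langle x,y,z\rangle$. In \cite{BY1} the Nagata automorphism was shown to have no lifting that fixes $z$. Theorem \ref{generators} gives a complete answer.

\begin{theorem}\label{lifting}
An automorphism of $F[x,y,z]$ is induced by an automorphism of $F\langle x,y,z\rangle$ if and only if it is tame.
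\end{theorem}

\noindent The Nagata automorphism is not tame in characteristic zero (Shestakov and Umirbaev \cite{SU}) or in characteristic at least $7$ (Kuroda \cite{K}). In these characteristics it therefore has no lifting at all.

\medskip

\noindent We do not settle stable tameness for free algebras of rank four or more. Remark \ref{four} indicates where our argument stops.

\section{\bf Proofs}

\noindent Let $A$ be the free algebra of rank three. A {\it basis} of $A$ is an ordered triple of free generators. Two bases are {\it equivalent} if one is obtained from the other by a sequence of substitutions of types i)--iii), each written in terms of the current basis. Permutations are products of substitutions of type i). Theorem \ref{generators} says that all bases are equivalent.

The following notation refers to whichever basis is currently called $(x,y,z)$. Put $R=F[z]$, so that $R$-bimodules are $S$-modules, and put $M=Sx\oplus Sy$. Then $A$ is the tensor algebra $T_R(M)$. We write $\deg$ for the degree in $x$ and $y$, with $\deg z=0$. A form $k=ax+by\in M$ is {\it primitive} if $a,b$ are coprime, and {\it unimodular} if $Sa+Sb=S$. A unimodular form can be made the second member of the basis by a substitution of type ii).

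A {\it flow} on an algebra $G$ is a linear map $\Theta:G\to G\otimes G$ such that
$$\Theta(gh)=\Theta(g)h+g\Theta(h),\qquad (\Theta\otimes1)\Theta=(1\otimes\Theta)\Theta,$$
and every element is killed by some iterate $\Theta_n:G\to G^{\otimes(n+1)}$ of $\Theta$. Here $g(u\otimes v)h=gu\otimes vh$. For a map satisfying the first identity, it is enough to check the other two conditions on generators. An example is the partial derivative $\partial_x$ on $A$, which sends $x$ to $1\otimes1$ and kills $y$ and $z$. Most of the work lies in the following statement.

\begin{theorem}\label{flows}
Let $\Theta$ be a nonzero flow on $A$ and let $\Theta(f)=0$. Then every basis is equivalent to a basis $(x,y,z)$ in which $f\in F\langle z,k\rangle$ for some primitive form $k$.
\end{theorem}

\noindent We begin with some preliminaries. The following properties of a free algebra are in Cohn's book \cite{C}. Submodules of free modules are free, of unique rank. Any column of elements can be multiplied by an invertible matrix so that its nonzero entries become left linearly independent. The units are scalars, and every invertible matrix is a product of elementary and diagonal matrices. Any $n$ generators of a free algebra of rank $n$ are free generators.

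Comparing highest and lowest components also gives:

\smallskip
\noindent (H) {\it If a cyclic submodule of a free graded module over a graded domain is graded, then its generator is homogeneous.}
\smallskip

Let $\Theta$ be a flow on a subalgebra $G$ of a free algebra. The free product $H=G*F[t]$ is a domain. Identify $g_0\otimes\dots\otimes g_n$ with $g_0tg_1t\cdots tg_n\in H$. Then $\Theta_n(gh)=\sum_i\Theta_i(g)\Theta_{n-i}(h)$, where $\Theta_0$ is the identity. So for $c\in F$ the formulas
$$e_c(g)=\sum_{n\ge0}c^n\Theta_n(g),\qquad e_c(t)=t$$
define an endomorphism of $H$. We have $e_c(\Theta_m(g))=\sum_n\binom{n+m}{m}c^n\Theta_{n+m}(g)$, whence $e_ce_{c'}=e_{c+c'}$. For $g\ne0$ let $\mu(g)$ be the degree of $e_1(g)$ in $t$. Thus $\mu(g)=0$ exactly when $\Theta(g)=0$.

\begin{lemma}\label{basic}
{\rm (a)} We have $\mu(gh)=\mu(g)+\mu(h)$. In particular, if a nonzero product lies in $\ker\Theta$, so do its factors. If $g\notin F$ and $r$ is a nonconstant polynomial, then $\mu(r(g))\ge\mu(g)$.

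\noindent {\rm (b)} If $\Theta(g)=\sum g_i\otimes h_i\neq0$, with the $g_i$ linearly independent and the $h_i$ linearly independent, then all $\mu(g_i)$ and $\mu(h_i)$ are less than $\mu(g)$.
\end{lemma}

\begin{proof}
Part (a) holds because $H$ is a domain. For (b), put $d=\mu(g)$. Then $0=\Theta_{d+1}(g)=\sum\Theta_d(g_i)\otimes h_i=\sum g_i\otimes\Theta_d(h_i)$.
\end{proof}

\noindent Suppose that $A$ is filtered by a degree function $\nu$ with a discrete set of nonnegative values, and that $\gr A$ is finitely generated. For a flow $\Theta\neq0$, the difference $\nu(\Theta(g))-\nu(g)$ has a maximum $\delta$, attained on a lift of one of the generators of $\gr A$. So $\Theta$ induces a nonzero flow $\bar\Theta$ on $\gr A$, homogeneous of degree $\delta$. We call it the {\it leading flow}. If $\Theta(f)=0$, then $\bar\Theta$ kills the leading form $\bar f$. If $\Theta$ is homogeneous for a further grading compatible with the filtration, so is $\bar\Theta$.

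\begin{lemma}\label{linearpart}
Let $\mathfrak m$ be the ideal of $A$ generated by $x,y,z$. If $\Theta$ is a nonzero flow on $A$ and $\ker\Theta\ne F$, then $\ker\Theta$ meets $\mathfrak m\setminus\mathfrak m^2$.
\end{lemma}

\begin{proof}
Let $i\geq 0$ be maximal with $\Theta(A)\subseteq\mathfrak m^i\otimes A$. Then $\Theta$ induces a nonzero map $\theta:\mathfrak m\to(\mathfrak m^i/\mathfrak m^{i+1})\otimes A$, and $\theta(uv)=\theta(u)v$ for $u\in\mathfrak m$. Take a nonzero $g=xg_1+yg_2+zg_3\in\ker\Theta$. As $\theta(x)g_1+\theta(y)g_2+\theta(z)g_3=0$, the $g_j$ are left linearly dependent. Hence the right $A$-module $\mathfrak m$ has a basis $p_1,p_2,p_3$ such that either $g=p_1q_1$, or $g=p_1q_1+p_2q_2$ with $q_1,q_2$ left linearly independent. In the first case $p_1$ is the required element, by Lemma \ref{basic}(a).

In the second case put $J=p_1A\oplus p_2A$. In the free right module $(A/J)\otimes A$ we have $\Theta(p_1)q_1+\Theta(p_2)q_2=0$. So $\Theta(J)\subseteq J\otimes A$. It follows that each $e_c$ preserves the free right $H$-module $E=p_1H\oplus p_2H$, where $H=A*F[t]$. Write $(e_1(p_1),e_1(p_2))=(p_1,p_2)C(t)$ with $C(t)\in GL_2(H)$. The matrix belonging to $e_c$ is then $C(ct)$.

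Consider the bipartite graph whose vertices are the lines $Fu$ and the planes $Fu+Fv$, for all bases $(u,v)$ of $E$, with edges given by inclusion. It is connected, because $GL_2(H)$ is generated by elementary and diagonal matrices. Let $Fu_0,Fu_1,\dots$ be the lines on a path without backtracking. Then $u_{i+1}=u_{i-1}c_i+u_ih_i$ with $c_i\in F^*$ and $h_i\in H\setminus F$. Express $u_i$ in the basis $(u_0,u_1)$. For $i\geq1$ the coefficient of $u_1$ is nonzero, since its total degree increases strictly with $i$. Hence the graph is a tree.

The automorphism $e_1$ acts on this tree. If $C(t)$ is a product of $r$ elementary and diagonal matrices, so is $C(nt)$ for every integer $n$. The orbit of $Fp_1+Fp_2$ under the powers $e_n$ of $e_1$ is therefore bounded. Thus $e_1$ fixes the centre of a bounded subtree. Since it sends lines to lines, it fixes a vertex.

So $E$ has a basis $(u,v)$ with $e_1(u)\in Fu+Fv$. Setting $t=0$ turns $(u,v)$ into a basis $(u',v')$ of $J$ and turns $e_1(u)$ into $u'$. Hence $e_1(u)=u$, and the terms linear in $t$ give $\Theta(u')=0$. Finally $u'\notin\mathfrak m^2$, because $u',v',p_3$ is a basis of $\mathfrak m$.
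\end{proof}

\begin{lemma}\label{kernel}
Grade $G=F\langle p,q,z\rangle$ by giving $p,q,z$ the weights $\sigma,1,0$, where $\sigma\ge1$. Let $\Theta\neq0$ be a homogeneous flow on $G$ whose kernel $K$ properly contains $R$. Then $K=F\langle z,j\rangle$, where

\noindent {\rm (a)} if $\sigma=1$, then $j=ap+bq$ with $a,b\in S$ coprime;

\noindent {\rm (b)} if $\sigma>1$, then $j=q$, or $j=p+h$ with $h\in F\langle z,q\rangle$ homogeneous of weight $\sigma$ (possibly zero).

\noindent If $\Theta$ is also homogeneous for other real weights of $p,q,z$, so is $j$.
\end{lemma}

\begin{proof}
Let $G^+$ be the sum of the components of positive weight, and let $K^+=K\cap G^+$. Then $G^+$ is a free right module on $p,q$ over the domain $G[z_l]=G\otimes F[z_l]$. Let $i$ be the least weight such that some $\Theta(g)$ has a nonzero component in $G_i\otimes G$. This component defines a nonzero homogeneous map $\theta:G^+\to G_i\otimes G$ of free $G[z_l]$-modules, and $\ker\theta\supseteq K^+\ne0$.

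Extend scalars to $G'=G\otimes F(z_l)$, a free algebra over the field $F(z_l)$. The image of $\theta$ becomes free, so its kernel becomes a free direct summand of rank one. A generator $j$ of this kernel is homogeneous by (H). Scale $j$ so that it lies in $G^+$ and is not divisible there by a nonconstant polynomial in $z_l$. For irreducible $r$, the ring $G\otimes F[z_l]/(r)$ is a domain. So Gauss's lemma gives $\ker\theta=j\cdot G[z_l]$.

Let $0\ne g\in K^+$ and write $g=j\cdot g'$ with $g'\in G[z_l]$. Then $g=e_1(j)\cdot e_1(g')$ in the free $H[z_l]$-module on $p,q,t$, where $H=G*F[t]$. Degrees in $t$ add in this product. Hence $j\in K$ and $g'\in K[z_l]$. Induction on the weight gives $K=F\langle z,j\rangle$. The lowest component of $K^+$ is $Sj$, so (H) gives the last assertion.

Let $ap+bq$ be the part of $j$ that is linear in $p,q$. Since $j$ generates a direct summand over $G'$, its two coordinates generate $G'$ as a left ideal. Their components of weight zero are $a$ and $b$, so $a,b$ are coprime in $F(z_l)[z_r]$. If $\sigma=1$, then $j=ap+bq$, and the scaling of $j$ gives (a).

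If $\sigma>1$, then exactly one of $a,b$ is nonzero, and it lies in $F[z_l]$. Now repeat the argument with left and right exchanged. We get a generator of the same module $Sj$, necessarily a scalar multiple of $j$, whose corresponding coefficient lies in $F[z_r]$. The coefficient is therefore a scalar, and (b) follows.
\end{proof}

\noindent Next we attach filtrations of $A$ to a primitive form $k=ax+by$. Define an $S$-linear map $\pi:M\to S$ by $\pi(x)=b$, $\pi(y)=-a$. Its kernel is $Sk$ and its image is $I=Sa+Sb$. For $\sigma>1$, give the elements of $R$ degree $0$, those of $Sk$ degree $1$, and the other elements of $M$ degree $\sigma$. Let $\nu_\sigma$ be the degree function of the resulting product filtration of $A$.

The modules $Sk$, $M$ and $I$ are free over $R$ on each side. Therefore
$$\gr A=G_k:=T_R(Sk\oplus Is)\ \subseteq\ \widehat G=F\langle s,k,z\rangle.$$
Here $\widehat G$ is free on $s,k,z$, with weights $\sigma,1,0$, and the leading form of $u\in M\setminus Sk$ is $\pi(u)s$. If $g=\sum g_n$ with $g_n\in M^{\otimes n}$, then
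\begin{equation}\label{nu}
\nu_\sigma(g)=\max_{g_n\neq0}\bigl(n+(\sigma-1)\rho(g_n)\bigr).
\end{equation}
In this formula $\rho(g_n)$ is the least $r$ such that $g_n$ is a sum of products of $n$ elements of $M$, with at most $r$ factors outside $Sk$ in each product. For $n=0$ we put $\rho=0$. Thus $\rho(g_n)=0$ exactly when $g_n\in F\langle z,k\rangle$.

\begin{lemma}\label{rigid}
Let $k=ax+by$ be nonzero and not unimodular.

\noindent {\rm (a)} A flow on $A$ that is homogeneous for $\deg$ and kills $k$ also kills $z$.

\noindent {\rm (b)} If $k$ is primitive, every homogeneous flow on $G_k$ kills $z$.
\end{lemma}

\begin{proof}
Call the flow $\Theta$. We may assume that $F$ is algebraically closed. Let $(\lambda,\kappa)$ be a common zero of $a$ and $b$, and put $z_1=z-\lambda$, $z_2=z-\kappa$. Then $k=z_1u+vz_2$ with $u,v\in M$.

In case (a) put $N=M$. If $v\in z_1N$, then $z_1$ is a factor of $k$ and Lemma \ref{basic}(a) applies. So we may assume that $v\notin z_1N$.

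In case (b) put $N=Sk\oplus Is$. We claim that $\pi(v)s\notin z_1N$. Otherwise $v\in z_1M+\gamma k$ for some $\gamma\in S$, and then $(1-(z_r-\kappa)\gamma)k\in z_1M$. As $k$ is primitive, $z_l-\lambda$ would divide $1-(z_r-\kappa)\gamma$, which is absurd. Now rename $\pi(u)s$ and $\pi(v)s$ as $u$ and $v$, so that $z_1u+vz_2=0$.

In both cases $\Theta$ is a homogeneous flow on $G=T_R(N)$ with $\Theta(z_1u+vz_2)=0$, and $v\in N\setminus z_1N$ is homogeneous of positive degree. Suppose that $\Theta(z)\neq0$. Write $\Theta(z)=\sum g_i\otimes h_i$ as in Lemma \ref{basic}(b), with the $g_i$ homogeneous and $g_1$ of largest degree. The Leibniz rule gives
$$\sum g_i\otimes h_iu+\sum vg_i\otimes h_i=0\quad\text{in }(G/z_1G)\otimes(G/Gz_2).$$
Nonzero elements of $Gz_2$ have $\mu\ge\mu(z)$, so the $h_i$ remain independent modulo $Gz_2$. Taking the terms whose left factor has the degree of $vg_1$, we get $vg_1\in z_1G$.

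Let $rR\ne R$ be the annihilator of $v$ in the right $R$-module $N/z_1N$. Since $G$ is a free left $R$-module, $g\mapsto vg$ embeds $G/rG$ in $(N/z_1N)\otimes_RG=NG/z_1NG$. Hence $g_1\in rG$. So $r$ is nonconstant and $\mu(g_1)\ge\mu(z)$, contrary to Lemma \ref{basic}(b).
\end{proof}

\begin{lemma}\label{step}
Let $\Theta\neq0$ be a flow on $A$, let $f\in\ker\Theta$ have $\deg f=n$, and let $k$ be primitive. Suppose that the top component $f_n$ lies in $F\langle z,k\rangle$ but $f$ does not. Suppose also that either $\Theta(z)=0$ or $k$ is not unimodular. Then a substitution of type {\rm iii)} makes $\deg f$ smaller than $n$.

If $\Theta$ and $k$ are homogeneous for some real weights $\omega$ of $x,y,z$, the new basis can be taken homogeneous with the same weights.
\end{lemma}

\begin{proof}
By \eqref{nu} there is a largest $\sigma>1$ with $\nu_\sigma(f)=n$. For this $\sigma$, the leading form $\bar f\in G_k$ involves $s$. The leading flow $\bar\Theta$ kills $\bar f$. It also kills $z$, by hypothesis or by Lemma \ref{rigid}(b).

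We extend $\bar\Theta$ to $\widehat G$. Its restriction to $Is$ is an $S$-linear map into the free $S$-module $\widehat G\otimes\widehat G$. Since $a$ and $b$ are coprime, it has the form $\gamma s\mapsto\gamma\xi$ for a unique $\xi$. Put $\bar\Theta(s)=\xi$. Coassociativity and nilpotence hold on $Is$, hence on $s$, because the tensor powers of $\widehat G$ are torsion-free over $S$. So we obtain a homogeneous flow on $\widehat G$.

As $\bar f$ involves $s$, Lemma \ref{kernel}(b) gives $\bar f\in F\langle z,s+h\rangle$, where $h\in F\langle z,k\rangle$ has weight $\sigma$. Regard $h$ as an element of $A$ and let $\tau=(x+bh,\,y-ah,\,z)$. This automorphism fixes $z$ and $k$, preserves $\nu_\sigma$, and acts on $G_k$ by $s\mapsto s+h$. So $g=\tau^{-1}(f)$ has $\nu_\sigma(g)=n$ and $\bar g\in F\langle z,s\rangle$.

By \eqref{nu} we have $\deg g\le n$, and $g_n$ is the part of $\bar g$ that does not involve $s$. That part is zero, since $n>0$. Hence $\deg g<n$, which means that $f$ has degree less than $n$ in the basis $(\tau x,\tau y,z)$.

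For the last assertion put $\omega(s)=\omega(x)+\omega(y)-\omega(k)$. The extended flow is $\omega$-homogeneous, hence so is $s+h$ by Lemma \ref{kernel}. Thus $\tau$ preserves the weights.
\end{proof}

\begin{lemma}\label{relative}
Give $x,y,z$ real weights $\omega$ with $\omega(z)>0$. Let $\Theta\ne0$ be an $\omega$-homogeneous flow on $A$ that kills $z$ and $g$. After passing to an equivalent homogeneous basis with the same weights and the same $z$, one of the following holds:

\noindent {\rm (a)} $g$ does not involve $x$, or does not involve $y$;

\noindent {\rm (b)} $g\in F\langle z,k\rangle$, where $k=ax+by$ is $\omega$-homogeneous and $a,b$ are nonzero homogeneous polynomials of positive degree.

\noindent In case {\rm (b)} every monomial of $g$ satisfies $\deg_z\ge\deg_x+\deg_y$.
\end{lemma}

\begin{proof}
Use induction on $n=\deg g$. If $g\in R$ there is nothing to prove. Otherwise apply Lemma \ref{kernel}(a) to the leading flow for $\deg$. We get $g_n\in F\langle z,k\rangle$, with $k$ primitive and $\omega$-homogeneous. If $g\notin F\langle z,k\rangle$, Lemma \ref{step} lowers $n$.

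So let $g\in F\langle z,k\rangle$. The coefficients $a,b$ are homogeneous polynomials, because $\omega(z)>0$. If one of them is a nonzero scalar, an elementary substitution puts $k$ in the basis and gives (a). Otherwise (b) holds.
\end{proof}

\noindent {\bf Proof of Theorem \ref{flows}.}
Suppose that the theorem fails for some equivalence class of bases. All bases below are taken from this class. In particular, $f$ involves all three members of each basis.

\medskip

\noindent {\it Step 1: choice of a basis.}
For a basis $X$, let $\mathcal N_X(f)\subset\mathbb R^3$ be the convex hull of the multidegrees of the monomials of $f$. For $Q\in\mathbb R^3$ let $|Q|$ be the sum of its coordinates, and put $\phi(Q)=(\min_iQ_i,\,|Q|)$. Order such pairs lexicographically. Then $\phi$ is monotone for the coordinatewise order. Let $\Phi(X)$ be the maximum of $\phi$ on $\mathcal N_X(f)$.

There is no infinite sequence $\Phi(X_1)>\Phi(X_2)>\cdots$. Indeed, $\Phi(X_i)$ is attained at a convex combination of four multidegrees, which together form a point of $\mathbb N^{12}$. By Dickson's lemma, for some $i<j$ the point for $X_i$ is coordinatewise at most the point for $X_j$. Using the same convex combination gives $\Phi(X_j)\ge\Phi(X_i)$.

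Choose $X$ with $\Phi(X)=(d,m)$ least. Then $d>0$, and
\begin{equation}\label{point}
\text{for every basis $X'$, the set $\mathcal N_{X'}(f)$ contains a point $\ge(d,d,d)$.}
\end{equation}

\noindent {\it Step 2: there is a basis in which $\deg f=2d$.}
Apply linear programming duality to the two rational maximization problems that define $d$ and $m$. It gives rational vectors $\mathbf v,\mathbf u\ge0$ with $|\mathbf v|=1$ such that all $Q\in\mathcal N_X(f)$ satisfy
\begin{equation}\label{dual}
\mathbf v\cdot Q\le d,\qquad \mathbf w\cdot Q\le m+d|\mathbf u|,\qquad\text{where }\mathbf w=(1,1,1)+\mathbf u.
\end{equation}
If a point $Q$ satisfies \eqref{dual} and $\phi(Q)\ge(d,m)$, then both inequalities are equalities.

Give the variables the positive weights $\omega=\mathbf v+\sqrt2\,\mathbf w$. An $\omega$-homogeneous element is homogeneous for both $\mathbf v$ and $\mathbf w$. Let $\bar f$ and $\bar\Theta$ be the leading form and the leading flow for $\omega$.

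Let $X'$ be any homogeneous basis with the same weights as $X$. It defines the same gradings, so \eqref{dual} holds on $\mathcal N_{X'}(f)$. By the choice of $X$, this polytope contains a point $P$ with $\phi(P)\ge(d,m)$. Equality holds in \eqref{dual} at $P$, so $P$ maximizes $\omega$. Thus
\begin{equation}\label{face}
P\in\mathcal N_{X'}(\bar f),\qquad P\ge(d,d,d),\qquad \mathbf v\cdot P=d.
\end{equation}

By Lemma \ref{linearpart}, $\bar\Theta$ kills a homogeneous element with nonzero linear part. The weights are positive, so after renaming the variables this element is $cz+r(x,y)$ with $c\in F^*$. Take it as the new $z$, and apply Lemma \ref{relative} to $\bar\Theta$ and $\bar f$.

Alternative (a) contradicts \eqref{face}. So (b) holds, and $P_z\ge P_x+P_y\ge2d$. By \eqref{face} this forces $v_z=0$. The form $k$ is $\mathbf v$-homogeneous and $a,b\neq0$, so $v_x=v_y=\frac12$. Hence $\deg f=2d$ in the resulting basis.

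\medskip

\noindent {\it Step 3: the contradiction.}
From now on let $\bar f$ and $\bar\Theta$ be the leading form and the leading flow for $\deg$ in this basis. Consider any homogeneous basis with weights $(1,1,0)$ for this grading. By \eqref{point},
\begin{equation}\label{top}
\text{the polytope of $\bar f$ contains a point $(d,d,d')$ with $d'\ge d$.}
\end{equation}

We claim that $\bar\Theta(z)=0$. By Lemma \ref{linearpart}, $\bar\Theta$ kills a homogeneous $j\in\mathfrak m\setminus\mathfrak m^2$. Then $j\in R$ or $j\in M$. If $j\in R$, the claim follows from Lemma \ref{basic}(a). If $j\in M$ is not unimodular, it follows from Lemma \ref{rigid}(a).

If $j$ is unimodular, a substitution of type ii) makes $j=y$. Apply Lemma \ref{relative} to $\bar\Theta$ and $\bar f$, with the weights $(1,1,0)$ and with the roles of $y$ and $z$ exchanged. In the new basis either $\bar f$ omits a variable, or all its monomials satisfy $\deg_y\ge\deg_x+\deg_z$. Both contradict \eqref{top}. This proves the claim.

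Now Lemma \ref{kernel}(a) gives $\bar f\in F\langle z,k\rangle$ with $k$ primitive. The form $k$ is not unimodular, since otherwise we could make $k=y$ and contradict \eqref{top}. Also $f\notin F\langle z,k\rangle$, by our assumption on the class. So Lemma \ref{step} gives a basis in which $\deg f<2d$. This contradicts \eqref{point}.\qed

\medskip

\noindent {\bf Proof of Theorem \ref{generators}.}
We show that any given basis is equivalent to any other basis $Y=(y_1,y_2,y_3)$. Apply Theorem \ref{flows} to the partial derivative $\partial_{y_3}$ of the basis $Y$ and to $f=y_1y_2$. The given basis is equivalent to a basis $(x,y,z)$ with $y_1y_2\in B=F\langle z,k\rangle$, where $k=ax+by$ is primitive.

By Lemma \ref{kernel}(a), $B$ is the kernel of the flow
$$x\mapsto b(1\otimes1),\qquad y\mapsto-a(1\otimes1),\qquad z\mapsto0.$$
Hence $y_1,y_2\in B$ by Lemma \ref{basic}(a). The retraction $A\to F\langle y_1,y_2\rangle$ that kills $y_3$ sends $z,k$ to two generators of $F\langle y_1,y_2\rangle$. These are free generators, so the retraction is injective on $B$. Therefore $B=F\langle y_1,y_2\rangle$. All automorphisms of a free algebra of rank two are tame \cite{Cz,ML}, so $(y_3,k,z)$ is a basis equivalent to $Y$.

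Since $y_3,k,z$ generate $A$, the $S$-module $M$ is generated by $k$ and the component of degree one of $y_3$. So $k$ is unimodular, and after a substitution of type ii) we may assume that $k=y$.

Now $(x,y,z)$ and $(y_3,y,z)$ are both bases. The chain rule for their partial derivatives reads $\partial_{y_3}(x)\,\partial_x(y_3)=1$ in the graded domain $A\otimes A^{\rm op}$. Thus $\partial_x(y_3)=c\in F^*$, and $y_3-cx\in\ker\partial_x=F\langle y,z\rangle$. The two bases differ by an elementary substitution.\qed

\medskip

\noindent The next lemma is known: see \cite{DY} for type ii), and \cite{BY2}, which follows Smith \cite{Sm}, for type iii). We include the short proof.

\begin{lemma}\label{stable}
The automorphisms of types {\rm ii)} and {\rm iii)} are tame after one variable $t$ is added.
\end{lemma}

\begin{proof}
By Suslin's theorem \cite{Su}, $SL_3(S)$ is generated by elementary matrices. So a matrix of $GL_2(S)$, bordered by $1$, is a product of elementary matrices and a diagonal matrix with entries in $F^*$. Each factor defines a tame automorphism of $F\langle x,y,z,t\rangle$ acting on $Sx\oplus Sy\oplus St$. This settles type ii).

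For type iii), start from $(x,y,z,t)$ and replace $t$ by $t_1=t+h$. Next replace $x,y$ by $x_1=x+bt_1$ and $y_1=y-at_1$. Since $ax_1+by_1=ax+by$, we have $h\in F\langle x_1,y_1,z\rangle$, and we may replace $t_1$ by $t_1-h=t$. Finally replace $x_1,y_1$ by $x_1-bt=x+bh$ and $y_1+at=y-ah$. Every replacement is elementary.
\end{proof}

\begin{remark}\label{four}
The obvious analogue of Lemma \ref{rigid} fails in rank four. The element $x_1x_2-x_3x_4$ is a non-unimodular linear form in $x_1,x_4$ over $F\langle x_2,x_3\rangle$. Yet it is killed by the flow $x_3\mapsto x_1\otimes1$, $x_2\mapsto1\otimes x_4$, $x_1,x_4\mapsto0$, which moves the coefficients.
\end{remark}

\noindent {\bf Proof of Theorems \ref{main} and \ref{coordinates}.}
The automorphisms that are tame after $t$ is added form a group. By Lemma \ref{stable} it contains the generators in Theorem \ref{generators}. This proves Theorem \ref{main}, and hence Theorem \ref{coordinates}.\qed

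\medskip

\noindent {\bf Proof of Theorem \ref{lifting}.}
Elementary automorphisms lift, hence so do tame ones. Conversely, it suffices to check that the generators in Theorem \ref{generators} induce tame automorphisms of $F[x,y,z]$. This is clear for type i). For type ii) it holds because $GL_2(F[z])$ is generated by elementary and diagonal matrices.

For type iii), write $a(z,z)=ca_1$ and $b(z,z)=cb_1$, with $c\in F[z]$ and with $a_1,b_1\in F[z]$ coprime. Choose $a_2,b_2\in F[z]$ with $a_2b_1-b_2a_1=1$, and put $k_1=a_1x+b_1y$, $k_2=a_2x+b_2y$. Then $(k_1,k_2,z)$ is tame. The induced automorphism fixes $k_1$ and $z$, and adds to $k_2$ a polynomial in $k_1$ and $z$. So it is tame as well.\qed

\section{\bf Acknowledgements}

\noindent Several ideas are borrowed. Flows are locally nilpotent coassociative double derivations; for double derivations see Van den Bergh \cite{VdB}, and for coassociative ones see Voiculescu \cite{Vo}. Passing to leading flows, also on singular graded algebras, follows the methods of Rentschler, Makar-Limanov and Kaliman for locally nilpotent derivations of commutative rings, described in \cite{Fr}. The tree in Lemma \ref{linearpart} is that of the Nagao--Cohn amalgam decomposition of $GL_2$, and the fixed point argument is Serre's \cite{Se}. The choice of basis in Step 1 resembles Varchenko's adapted coordinates \cite{Va}.

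\end{document}
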